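# Learning Gaussian Polytopes with Anchored Linear Programs: Polynomial Dependence on the Accuracy

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that intersections of $k$ halfspaces in $\mathbb R^d$ can be learned under the Gaussian distribution, to error $\varepsilon$, in time $\mathrm{poly}(d,1/\varepsilon)\cdot\exp((\log k)^{O(1)})$. The degree of the polynomial is an absolute constant, and nothing is assumed about the halfspaces. The time is therefore polynomial for $k$ up to $\exp((\log (d/\varepsilon))^{c})$, where $c>0$ is absolute. For $\varepsilon=1/d$, earlier methods reach polynomial time only when $k$ is at most logarithmic in $d$. Our method adapts the anchored relaxation that Bahmani and Romberg introduced for phase retrieval. Positive examples impose linear inequalities on the facets, an anchor selects one solution, and a Vapnik–Chervonenkis bound certifies it. The main work is to construct the anchors.

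## 1 Introduction

Let $\gamma$ be the standard Gaussian measure on $\mathbb R^d$, and let

$$K=\bigcap_{i=1}^k H_i,\qquad H_i=\{x:\langle w_i,x\rangle\le t_i\},\qquad |w_i|=1, \tag{1}$$

be an unknown polytope. We observe independent points $x\sim\gamma$, labeled positive if $x\in K$ and negative otherwise. The goal is to find a set $P$ with $\gamma(P\triangle K)\le\varepsilon$. Polynomially many examples suffice, but the computational complexity has been open since the work of Blum and Kannan (1997). To our knowledge, every earlier algorithm for general $K$ either takes time exponential in a power of $k$ or has an exponent of $d$ or $1/\varepsilon$ that grows with the parameters. For example, no polynomial-time algorithm was known for $k=\log^2 d$ and $\varepsilon=1/d$.

We start from an idea of Bahmani and Romberg (2017). They relax phaseless measurements to inequalities, maximize the correlation with a rough *anchor* vector over the resulting polytope, and control all feasible errors at once with VC theory. In our problem, a set $\mathcal X$ of positive examples gives one linear inequality per point on the parameters of every facet. For an anchor $a\in\mathbb R^d$ we solve

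$$\max_{v,t}\ \langle v,a\rangle-t\quad\text{subject to}\quad \langle v,x\rangle\le t\ \ (x\in\mathcal X),\qquad \|v\|_\infty\le1. \tag{2}$$

Lemma 1 shows that if $a$ lies outside $K$ and near the centroid of a log-concave measure, then the resulting halfspace removes a quarter of that measure and almost none of $K$. The loss on $K$ is governed by the size of $\mathcal X$, not by the precision of $a$. Thus the expensive search for anchors can work at a coarse precision.

Our main result, Theorem 1 in Section 2.5, is that repeated use of (2) learns $K$ in time

$$\mathrm{poly}(d,1/\varepsilon)\cdot\exp\big((\log k)^{O(1)}\big).$$

### 1.1 Choosing the anchor vector

The examples that the current hypothesis misclassifies may have probability only $\varepsilon$. We therefore zoom in, reweighting the data by log-concave factors until such examples are no longer rare. At least a $1/k$ fraction of them violate a single facet, and there are two cases.

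**Distant facets.** If the points violating this facet have a mean far from that of the positive examples, we find a separating direction from low-order moments of the negative examples.

**Nearby facets.** Otherwise the distribution of positive examples ends abruptly near its mean. This forces a large cumulant in the direction of the facet normal, which lets us approximate the normal.

Each cut shrinks the positive mass much more than the negative mass, so the whole zoom loses only a factor $\mathrm{poly}(\varepsilon)$. Each step can also be checked on data. Hence the costs of the steps add rather than multiply.

### 1.2 Related work

Klivans, O'Donnell and Servedio (2008) learn $K$ in time $d^{O(\log k/\varepsilon^2)}$. Vempala (2010) reduces the dimension to $k$ by principal component analysis and obtains $\mathrm{poly}(d)(k/\varepsilon)^{O(k)}$.

The closest recent work is by Diakonikolas, Iakovidis, Kane and Ma (2026). In a one-sided learning model with a Gaussian reference measure, they learn intersections of halfspaces with exponent $O(\log(k/\varepsilon))$ in $d$. They also show that statistical query algorithms need this exponent in that model. Even after reduction to dimension $k$, and ignoring other factors, such a bound gives $(k/\varepsilon)^{O(\log k)}$. Our improvement uses the fact that the positive examples are log-concave.

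Following the distribution-free algorithm of Alman, Patel and Servedio (2026), Patel and Vempala (2026) learn polyhedra with margin $\rho$ in time $\mathrm{poly}(k,1/\varepsilon,1/\rho)\exp(O(\sqrt{d\log(1/\rho)\log k}))$. With $d=k$ and $\rho=\mathrm{poly}(\varepsilon/k)$, this is polynomial in $1/\varepsilon$ only if $k\log k=O(\log(1/\varepsilon))$.

Several of our ingredients have precedents.

- The localized random walk in Lemma 4 follows Diakonikolas, Kane, Kontonis, Tzamos and Zarifis (2022) and Diakonikolas, Ren and Zarifis (2024).
- Sum-of-squares moment bounds under a Poincaré inequality are due to Kothari and Steinhardt (2017). The polynomials in Lemma 8(i) were used for clustering by Liu and Li (2022).
- Minimum-norm pseudo-expectations come from list decoding (Karmalkar, Klivans and Kothari, 2019; Raghavendra and Yau, 2020).
- Lemma 8(ii) is a quantitative Marcinkiewicz-type statement; compare Michelen and Sahasrabudhe (2019).
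- Lemma 9 is a form of Vempala's reduction. Its proof is in the spirit of De Philippis and Figalli (2017).

### 1.3 Variations and Extensions

We do not obtain polynomial dependence on $k$. The exponent of $\log k$ is large and has not been optimized, and we report no experiments. The output is a polytope, but it may have more than $k$ facets. Label noise destroys the log-concavity that we use, so tolerating it would need further ideas.

## 2 Theoretical Analysis

Until Theorem 1, the dimension is $n\le k$, and we assume $k\ge2$, $\varepsilon\le1/3$ and $\gamma(K)\ge\varepsilon$. Set

$$L=\log(1/\varepsilon),\quad \ell=\lceil C_0\log(k+L)\rceil,\quad \beta=e^{-\ell^3},\quad \alpha=e^{-\ell^4},\quad \sigma=\ell^{-4},\quad B=\ell^3 .$$

The absolute constant $C_0$ is large enough that $k,L\le e^{\ell/10}$ and that all our comparisons between explicit functions of $\ell$ hold.

A quantity is *affordable* if it is at most $\exp(O(L)+\ell^{O(1)})$. Any fixed power of $\log L$ is $O(L)$, so an affordable quantity is at most $\mathrm{poly}(1/\varepsilon)\exp((\log k)^{O(1)})$.

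A measure is *strongly log-concave* (SLC) if its density is $e^{-|y|^2/2}$ times a log-concave function. Restriction to a convex set preserves this property. The standard facts (A1)–(A6) are stated in Appendix A.

We count real arithmetic operations. Linear programs, semidefinite programs and eigendecompositions are treated as polynomial-time primitives. Masses, quantiles and moments are estimated from fresh examples, to accuracies whose reciprocals are affordable. A subroutine that exceeds its budget is stopped. By repetition, failures can be made rare enough for a union bound over the whole run, and we condition on there being none.

### 2.1 Geometry of the anchored program

**Lemma 1.** *Suppose that every halfspace $H\supseteq\mathcal X$ has $\gamma(K\setminus H)\le\zeta$. Let $\mu$ be a log-concave probability measure with mean $m$ and covariance $\Sigma$. If $a\notin K$ and $|\Sigma^{-1/2}(a-m)|\le1/10$, then a solution of (2) defines a halfspace $H=\{x:\langle v,x\rangle\le t\}$ with*

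$$\gamma(K\setminus H)\le\zeta,\qquad \mu(H^c)\ge1/4 .$$

*Proof.* The first inequality follows from feasibility. A facet violated by $a$ is feasible and has positive objective value, so the solution has $\langle v,a\rangle>t$. Under $\mu$, the variable $\langle v,x\rangle$ is log-concave, and $\langle v,a\rangle$ is within a tenth of a standard deviation of its mean. By (A3), it exceeds $\langle v,a\rangle$ with probability at least $1/e-1/10>1/4$. ∎

### 2.2 Anchors for pseudo-moment bodies

Let $\mathcal E_j$ be the set of linear functionals $\tilde{\mathbb E}$ on forms of degree $2j$ in $v\in\mathbb R^n$ that are nonnegative on squares and satisfy $\tilde{\mathbb E}|v|^{2j}=1$. This is a compact spectrahedron of size $n^{O(j)}$. It contains evaluation at every unit vector, and its moment tensors $\tilde{\mathbb E}v^{\otimes2j}$ have Frobenius norm at most 1. To each element we attach

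$$\varphi(y)=\big(\tilde{\mathbb E}\langle v,y\rangle^{2j}\big)^{1/2j}.$$

**Lemma 2.**

(i) *$\varphi$ is a seminorm and $\varphi(y)\le|y|$.*

(ii) *If $X$ is SLC, then $\mathbb E\varphi(X-\mathbb EX)\le2j$.*

(iii) *If $\varphi(a)>0$, then $g=\nabla\varphi(a)$ has $|g|\le1$, and for every $b$,*

$$\langle g,b\rangle\ \ge\ \varphi(a)-\varphi(a-b)\ \ge\ \varphi(b)-2\varphi(a-b).$$

The vector $g$ also solves an anchored program: it maximizes $\langle a,\cdot\rangle$ over the dual ball of $\varphi$.

*Proof.* Write $f\preceq f'$ if $f'-f$ is a sum of squares.

(i) The second derivative of $\varphi^{2j}$ in direction $h$ is $2j(2j-1)\tilde{\mathbb E}(\langle v,y\rangle^{j-1}\langle v,h\rangle)^2\ge0$. Thus $\varphi$ is the gauge of a symmetric convex set. Also $\langle v,y\rangle^{2j}\preceq|v|^{2j}|y|^{2j}$.

(ii) Assume $\mathbb EX=0$ and put $m_i(v)=\mathbb E\langle v,X\rangle^i$. The Poincaré inequality for $\langle S,X^{\otimes i}\rangle$ says that a certain quadratic form in the symmetric tensor $S$ is positive semidefinite. Substituting $S=v^{\otimes i}$ gives

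$$m_{2i}-m_i^2\preceq i^2|v|^2m_{2i-2}.$$

Lagrange's identity gives $m_i^2\preceq m_2m_{2i-2}$, and $m_2\preceq|v|^2$. Hence $m_{2i}\preceq(i^2+1)|v|^2m_{2i-2}$. Iterating yields $\mathbb E\varphi(X)^{2j}=\tilde{\mathbb E}m_{2j}\le(2j)^{2j}$.

(iii) Use $\langle g,a\rangle=\varphi(a)$, the bound $\langle g,\cdot\rangle\le\varphi$, and the triangle inequality. ∎

### 2.3 Locating a nearby facet

The procedures in this subsection use $\exp(\ell^{O(1)})$ samples and time. They do not know the vectors $u$ and $w$ in the statements.

**Lemma 3.** *Let $X$ be SLC, and let $u$ be a unit vector with $\langle u,X-\mathbb EX\rangle\le5B$ almost surely and $\mathrm{Var}\langle u,X\rangle\ge\ell^{-14}$. From samples of $X$, with probability at least $\exp(-\ell^{O(1)})$, we can produce $g$ with $|g|\le1$ and $\langle g,u\rangle\ge\delta$, where $\delta=\ell^{-O(1)}$ is a fixed number.*

*Proof.* Apply Lemma 8 with $R=320B\ell^{28}$ and $J=4(400R)^2$. Guess the order $j\in(J,2J]$ that it provides.

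Estimate the tensor $T_j$ of that lemma to Frobenius error $(200R)^{-j}/2$. Its entries are polynomials in moments of order at most $j$, so $\exp(\ell^{O(1)})$ samples suffice. Dividing the estimate by $2^j$ gives a tensor $T$ with

$$\|T\|_F\le1,\qquad |\langle T,u^{\otimes j}\rangle|\ge\kappa^j,\qquad \kappa=1/(800R).$$

Among the elements of $\mathcal E_j$ with $\tilde{\mathbb E}\langle T,v^{\otimes j}\rangle^2\ge\kappa^{2j}$, choose the one whose moment tensor $W$ has least Frobenius norm. Then $\|W\|_F\ge\langle W,T\otimes T\rangle\ge\kappa^{2j}$. Evaluation at $u$ is feasible, so optimality gives

$$\varphi(u)^{2j}=\langle W,u^{\otimes2j}\rangle\ge\|W\|_F^2\ge\kappa^{4j}.$$

Draw a standard Gaussian anchor $a$ and output $\nabla\varphi(a)$. Write $a=\tau u+z$ with $z\perp u$. Jensen's inequality and Lemma 2(ii) give $\mathbb E\varphi(z)\le2j$. The independent events $\varphi(z)\le4j$ and $\tau\ge16j/\kappa^2$ therefore both occur with probability at least $\exp(-\ell^{O(1)})$. In that case, Lemma 2(iii) with $b=\tau u$ gives

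$$\langle\nabla\varphi(a),u\rangle\ge\kappa^2-8j/\tau\ge\kappa^2/2=:\delta. \qquad∎$$

**Lemma 4.** *Let $\rho$ be an SLC probability measure with mean of norm at most 1 and covariance at least $\sigma^2I$. Suppose that $\rho$ is supported in $\{\langle w,y\rangle\le t_*\}$, where $|w|=1$ and $t_*\le B$. With probability at least $\exp(-\ell^{O(1)})$, we can produce $(v,t,r)$ such that*

$$|v-w|\le r,\qquad t_*\le t\le t_*+Br/4,\qquad \rho\big(\langle w,y\rangle>t-Br\big)<2\alpha. \tag{3}$$

*Proof.* Since $t_*\in[-1,B]$, we can guess the least multiple $t$ of $\alpha\sigma/4$ with $t\ge t_*$. Put $r_i=(1-\delta^2/8)^i$. Let $i_*$ be the first index for which the last inequality in (3) holds with $r=r_i$.

The density of $\langle w,y\rangle$ is at most $1/\sigma$. Hence $i_*\le\ell^{O(1)}$ and $Br_{i_*}\ge\alpha\sigma$, which gives the middle condition in (3). We guess $i_*$ as well.

Start from $v=0$. It suffices to show that, for $i<i_*$, we can pass from $|v-w|\le r=r_i$ to $|v-w|\le r_{i+1}$ with probability at least $\exp(-\ell^{O(1)})$. The procedure guesses which of the following cases holds.

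If $|v-w|\le r/2$, keep $v$. Otherwise put $u=(w-v)/|w-v|$. By (A2), the cap $\{\langle v,y\rangle>t-2Br\}$ has mass at least

$$2\alpha-e^{-(B-1)^2/2}\ge\alpha .$$

Let $X$ have law $\rho$ conditioned on this cap. It is SLC, and $|\mathbb EX|\le B$. On its support, $\langle w-v,X\rangle\le2Br$. Therefore $\langle u,X-\mathbb EX\rangle\le5B$.

Put $s=\ell^{-7}$. If $\mathrm{Var}\langle u,X\rangle\ge s^2$, Lemma 3 supplies $g$ with $|g|\le1$ and $\langle g,u\rangle\ge\delta$.

If not, estimate the covariance of $X$ to operator error $s^2$. Let $U$ be spanned by the eigenvectors of the estimate with eigenvalues at most $4s^2$. The projection of $u$ on $U$ has squared norm at least $1/2$.

We claim that $\dim U<m:=2\ell^4$. Otherwise, project on an $m$-dimensional subspace of $U$. By Markov's inequality, some ball of radius $s\sqrt{10m}$ there has marginal $\rho$-mass at least $\alpha/2$. By (A4), that mass is at most $(Cs\sqrt m/\sigma)^m\le2^{-m}<\alpha/2$, a contradiction. So a random signed eigenvector $g$ from $U$ has $\langle g,u\rangle\ge(2m)^{-1/2}\ge\delta$ with probability at least $1/(2m)$.

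In both cases, replace $v$ by $v'=v+(\delta r/2)g$. Then

$$|v'-w|^2\le r^2-\delta^2r^2/2+\delta^2r^2/4\le r_{i+1}^2. \qquad∎$$

### 2.4 Zooming in on the misclassified examples

Fix a known polytope $P$, the current hypothesis. A *window* is a measure $\lambda=\omega\mathbf 1_P\gamma$, where $\omega$ is a product of indicators of halfspaces and of factors $e^{-f^2/2}$ with $f$ affine. We sample from it by rejection. Write

$$p=\lambda(K),\qquad q=\lambda(K^c),\qquad \chi=\min\{1,q/p\}.$$

Let $\bar\lambda$, $\rho$ and $\nu$ be the normalized restrictions of $\lambda$ to $\mathbb R^n$, $K$ and $K^c$, respectively.

Put $M=I+\sum_f\nabla f\nabla f^{\mathsf T}$. Completing the square gives

$$\lambda(\mathbb R^n)\le(\det M)^{-1/2}. \tag{4}$$

We work in coordinates $y=M^{1/2}(x-x_0)$, where $x_0$ estimates the mean of $\rho$ well enough that $|\mathbb E_\rho y|\le\sigma$. In these coordinates $\lambda$ is SLC. We again write the facets as $\langle w_i,y\rangle\le t_i$ with $|w_i|=1$, so $t_i\ge-1$.

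The window is *regular* if $p\ge e^{-9L}$ and $q\ge e^{-12L}$. It is *round* if $\rho$ has covariance at least $\sigma^2I$.

In a regular window, (A2) gives $|\mathbb E_{\bar\lambda}y|\le1+\sqrt{18L}$, and $\nu\le e^{12L}\bar\lambda$. By concentration, for $S=e^\ell$ and every unit vector $e$,

$$\bar\lambda\big(|\langle e,y\rangle|>S\big)\le\alpha e^{-9L},\qquad \mathbb E_\nu|y|^{4\ell}\le\big(C(n+L+\ell)\big)^{2\ell}\le e^{\ell^2}. \tag{5}$$

Call $v$ *useful* if some halfspace $Z=\{\langle v,y\rangle>\tau\}$ has $\rho(Z)\le\beta/2$ and $\nu(Z)\ge2\beta^{1/4}$. To test a direction, place $\tau$ at the empirical upper $\beta$-quantile under $\rho$, and accept if the estimated $\nu$-mass is at least $\frac32\beta^{1/4}$. Every useful direction is accepted. Every accepted halfspace satisfies

$$\beta/2<\rho(Z)\le2\beta,\qquad \nu(Z)\ge\beta^{1/4}. \tag{6}$$

**Lemma 5.** *In a regular, round window, a list containing a useful direction can be found at affordable cost.*

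*Proof.* Let $\nu_i$ be $\lambda$ conditioned on $H_i^c$, let $m_i$ be its mean, and put $\pi_i=\lambda(H_i^c)/q$. Each $\nu_i$ is SLC, and

$$\pi_i\nu_i\le\nu\le\sum_h\pi_h\nu_h .$$

Fix $i$ with $\pi_i\ge1/k$, and put $D=\ell^2$. We repeat both of the following procedures $\exp(\ell^{O(1)})$ times.

*Case $|m_i|<D$.* Then $t_i\le\langle w_i,m_i\rangle\le B$, so Lemma 4 applies to this facet. Given (3), put $Z=\{\langle v,y\rangle>t-Br/2\}$. By (A2),

$$\rho(Z)\le2\alpha+e^{-(B/2-1)^2/2}\le\beta/2 .$$

A point of $H_i^c$ lies in $Z$ unless $\langle w_i-v,y\rangle>Br/4$. That event has $\nu_i$-probability at most $e^{-(B/4-D)^2/2}\le1/2$. So $\nu(Z)\ge1/(2k)$, and $v$ is useful.

*Case $|m_i|\ge D$.* Estimate $\mathbb E_\nu y^{\otimes2\ell}$ to Frobenius error 1, and maximize the resulting estimate of $\mathbb E_\nu\varphi^{2\ell}$ over $\mathcal E_\ell$. Evaluation at $m_i/|m_i|$ is feasible. By Jensen's inequality, the maximizer therefore satisfies

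$$\mathbb E_\nu\varphi^{2\ell}\ge D^{2\ell}/k-2\ge2(D/2)^{2\ell}.$$

Cauchy–Schwarz and (5) now give $\nu(\varphi>D/2)\ge e^{-\ell^2}$. Hence some index $h$ has $\pi_h\nu_h(\varphi>D/2)\ge e^{-2\ell^2}$. By Lemma 2 and (A2),

$$\nu_h\big(\varphi(y-m_h)>D/8\big)\le e^{-(D/8-2\ell)^2/2}\le e^{-2\ell^2}/2 .$$

Draw an anchor $a\sim\nu$. With probability at least $e^{-2\ell^2}/2$, both $\varphi(a)>D/2$ and $\varphi(a-m_h)\le D/8$. Then $g=\nabla\varphi(a)$ has $\langle g,m_h\rangle\ge3D/8$ by Lemma 2(iii). For $Z=\{\langle g,y\rangle>D/4\}$, concentration gives

$$\rho(Z)\le e^{-(D/4-1)^2/2}\le\beta/2,\qquad \nu(Z)\ge\pi_h/2\ge2\beta^{1/4}. \qquad∎$$

**Lemma 6.** *If $\gamma(P\cap K)\ge\varepsilon/2$ and $\gamma(P\setminus K)\ge\varepsilon$, then a regular, round window with $\chi\ge\beta$ can be found at affordable cost.*

*Proof.* Start with $\omega=1$. In each iteration, estimate $\chi$ and declare the window *sparse*, guaranteeing $\chi\le2\beta$, or *dense*, guaranteeing $\chi\ge\beta$. Estimate the covariance of $\rho$ as well. This either certifies roundness or gives a unit vector $u$ for which $Y=\langle u,y\rangle$ has variance at most $3\sigma^2$. Then proceed as follows.

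1. If the window is certified round and is dense, stop.
2. If it is certified round and is sparse, find a halfspace satisfying (6) by Lemma 5, and multiply $\omega$ by its indicator. Call this a *cut*.
3. Otherwise, if the window is sparse and one of $\pm u$ is accepted, make the corresponding cut. In all remaining cases, multiply $\omega$ by $\exp(-(10^4-1)Y^2/2)$. Call this a *squeeze*.

Primes denote values after a step. Cuts occur only in sparse windows, so (6) gives

$$p'\ge\beta p/2,\qquad \chi'\ge\beta^{-1/2}\chi. \tag{7}$$

We claim that a squeeze satisfies

$$\det M'=10^4\det M,\qquad p'\ge p/2,\qquad \chi'\ge\chi/2. \tag{8}$$

The determinant identity is immediate. The squeezing factor exceeds $0.6$ on $E=\{|Y|\le1/100\}$. Since $\mathbb E_\rho Y^2\le4\sigma^2$, (A3) gives $\rho(E^c)\le\beta/2$, and hence $p'\ge p/2$. Because $p'\le p$, it remains to prove

$$\lambda(E\setminus K)\ge\tfrac56\chi p .$$

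In a sparse window, neither of $\pm u$ was useful. Thus $\nu(E^c)\le4\beta^{1/4}\le1/6$, which suffices.

In a dense window, move all facets outward by a common amount, possibly infinite, to obtain a convex set $K^+\supseteq K$ with $\lambda(K^+)=(1+\chi)p$. Let $\rho^+\ge\rho/2$ be $\lambda$ conditioned on $K^+$. Markov's inequality gives $\rho^+(|Y|\le4\sigma)\ge3/8$. By (A3) and Chebyshev's inequality, $Y$ has standard deviation at most $22\sigma$ and mean at most $40\sigma$ in absolute value under $\rho^+$. So (A3) gives $\rho^+(E^c)\le\beta/12$. Consequently $\lambda(E\setminus K)\ge(\chi-\beta/6)p\ge\frac56\chi p$, which proves (8).

Suppose that $b$ squeezes and $c$ cuts have been made, and put $h=c\log(1/\beta)$. By (4), (7) and (8),

$$1\ge\chi\ge\varepsilon2^{-b}e^{h/2},\qquad 100^{-b}\ge p\ge(\varepsilon/2)2^{-b}e^{-1.1h}.$$

The first chain gives $h\le2L+1.4b$. Substituting in the second gives $b\le2L$, and then $h\le5L$. It follows that $p\ge e^{-9L}$, $\chi\ge e^{-3L}$ and $q\ge\chi p\ge e^{-12L}$.

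By induction, every window visited is regular, so every step is affordable. The process stops after at most $7L$ steps. ∎

**Lemma 7.** *In a regular, round window with $\chi\ge\beta$, an affordable list of anchors can be computed at affordable cost. One of them satisfies the hypotheses on $a$ in Lemma 1, with $\mu$ equal to $\lambda$ conditioned on a halfspace $Z$ of mass $\lambda(Z)\ge\beta e^{-9L}/(8k)$.*

*Proof.* Call facet $i$ *heavy* if $\rho(\langle w_i,y\rangle>t_i-\sqrt\alpha)\ge2\alpha$, and *light* otherwise. We first find a heavy facet that removes much of $\bar\lambda$.

Let $G(s)$ be the $\bar\lambda$-mass of the polytope obtained by moving every light facet outward by $s$. It is log-concave by (A5), and $G(-\sqrt\alpha)\ge(1-2k\alpha)G(0)$. Hence

$$G(2S)\le e^{8kS\sqrt\alpha}\,G(0)\le(1+\beta/4)\,G(0).$$

By (5), deleting the moved facets adds at most $k\alpha e^{-9L}\le\beta G(0)/4$. Also $G(0)=\bar\lambda(K)\le1/(1+\beta)$. So the intersection of the heavy halfspaces has mass at most $(1+\beta/2)/(1+\beta)\le1-\beta/4$. Some heavy facet therefore has

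$$\bar\lambda(H_i^c)\ge\beta/(4k).$$

Heaviness and (A2) imply $t_i\le B$, so Lemma 4 applies. Repeat it $\exp(\ell^{O(1)})$ times, and consider a run satisfying (3). Heaviness forces $t-Br>t_i-\sqrt\alpha$, and hence $3Br/4<\sqrt\alpha$. With $\Delta=\beta^2$, we obtain

$$0\le t-t_i\le\Delta,\qquad rS\le\Delta .$$

Put $Z=\{\langle v,y\rangle>t+2\Delta\}$. Under $\rho$, the standard deviation of $\langle w_i,y\rangle$ is at least $\sigma$. Under $\bar\lambda$, it is therefore at least $\sigma/(CL)$ by (A3), so the density is at most $e^{2\ell}$. The set $Z$ contains every point with $\langle w_i,y\rangle>t_i+4\Delta$ and $|\langle v-w_i,y\rangle|\le rS$. Using (5),

$$\bar\lambda(Z)\ge\frac{\beta}{4k}-4\Delta e^{2\ell}-\alpha\ge\frac\beta{8k}.$$

Let $m$ and $\Sigma\preceq I$ be the mean and covariance of $\lambda$ conditioned on $Z$. By (A2), $|m|\le S$. Thus

$$\langle w_i,m\rangle\ge\langle v,m\rangle-rS>t_i+\Delta .$$

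An affordable number of samples gives an empirical mean $a$ with $|\Sigma^{-1/2}(a-m)|\le\Delta/2$. This point lies outside $H_i$ and is the required anchor. ∎

### 2.5 Guarantees for Gaussian examples

**Theorem 1.** *There are an absolute constant $C$ and a randomized algorithm with the following property. Given $d$, $k\ge2$, $\varepsilon\in(0,1/3]$, and Gaussian examples labeled by any polytope $K$ of the form (1), the algorithm uses at most*

$$(d/\varepsilon)^C\exp\big(C(\log k)^C\big)$$

*examples and time. With probability at least $9/10$, it returns a polytope $P$ with $\gamma(P\triangle K)\le\varepsilon$.*

*Proof.* It suffices to reach error $4\varepsilon$. A preliminary estimate either certifies $\gamma(K)\le2\varepsilon$, in which case we return the empty set, or certifies $\gamma(K)\ge\varepsilon$.

First suppose that the dimension is $n\le k$. Put

$$\Gamma=\beta e^{-9L}/(32k),\qquad \zeta=\varepsilon\Gamma/4 .$$

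By (A1), an affordable sample $\mathcal X$ of positive examples satisfies the first hypothesis of Lemma 1. This hypothesis concerns all halfspaces at once, so $\mathcal X$ can be reused with adaptively chosen anchors.

Start with $P=\mathbb R^n$. In each round, estimate $\gamma(P\setminus K)$. Either we certify that it is at most $2\varepsilon$ and stop, or we certify that it is at least $\varepsilon$. In the latter case, apply Lemmas 6 and 7 and solve (2) for every anchor in the list.

Since $\lambda\le\mathbf 1_P\gamma$, Lemma 1 shows that one of the resulting halfspaces removes Gaussian mass at least $\Gamma$ from $P$. Estimate these masses within $\Gamma/4$, and intersect $P$ with the best halfspace. This removes at least $\Gamma/2$.

There are thus at most $2/\Gamma$ rounds. Throughout, $\gamma(K\setminus P)\le2\zeta/\Gamma=\varepsilon/2$, so the hypotheses of Lemma 6 persist. The final error is at most $3\varepsilon$, and the total cost is affordable.

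Now suppose that $d>k$. Let $N$ be the affordable sample budget of the algorithm just described in dimension $k$. Apply Lemma 9 with $\xi=\min\{\varepsilon,1/(100N)\}$, at cost $\mathrm{poly}(d,k/\xi)$. This gives a $k$-dimensional subspace $V$ and a polytope $K'$ whose normals lie in $V$.

With probability at least $0.99$, the polytopes $K$ and $K'$ agree on $N$ fresh examples. Run the algorithm on their projections to $V$, and return the cylinder over its output. The error is at most $3\varepsilon+\xi\le4\varepsilon$. ∎

## A Tools from statistical learning theory and analysis

**(A1)** (Vapnik and Chervonenkis, 1971.) For any probability measure on $\mathbb R^n$ and $\zeta\le1/2$, a sample of size $O(n\zeta^{-2}\log(1/\zeta))$ estimates the masses of all halfspaces within $\zeta$, with probability at least $0.99$.

**(A2)** (See Ledoux, 2001.) If $X$ is SLC, then

$$\mathrm{Var}f(X)\le\mathbb E|\nabla f(X)|^2,\qquad \mathbb Ee^{\langle z,X-\mathbb EX\rangle}\le e^{|z|^2/2}.$$

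For 1-Lipschitz $f$, we have $\mathbb P(f(X)>\mathbb Ef(X)+s)\le e^{-s^2/2}$. By Jensen's inequality, conditioning on an event of probability $\theta$ moves the mean by at most $\sqrt{2\log(1/\theta)}$.

**(A3)** (Lovász and Vempala, 2007.) A real log-concave variable $Y$ with standard deviation $s$ has density at most $1/s$. It satisfies Grünbaum's inequality $\mathbb P(Y\ge\mathbb EY)\ge1/e$, and $\mathbb P(|Y-\mathbb EY|>\tau s)\le e^{1-\tau}$. Consequently, its standard deviation conditional on an event of probability $\theta$ is at most $Cs\log(e/\theta)$.

**(A4)** (Lovász and Vempala, 2007.) A log-concave density on $\mathbb R^m$ with identity covariance is at most $2^{8m}m^{m/2}$.

**(A5)** Marginals of log-concave functions are log-concave (Prékopa, 1973). Every SLC law is the law of $F(G)$, where $G$ is standard Gaussian and $F$ is a Lipschitz gradient map with $0\preceq DF\preceq I$ (Caffarelli, 2000).

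**(A6)** If $f=\sum_{j\ge1}f_jz^j$ is analytic on $|z|<R$ and $\mathrm{Re}f\le A$, then $|f_j|\le2A/R^j$ (Borel–Carathéodory). If $z_1,\dots,z_J\in\mathbb C$ and $\max_a|z_a|=1$, then

$$\max_{J<j\le2J}\Big|\sum_az_a^j\Big|\ge2(16e)^{-J}.$$

This is a case of Turán's second main theorem (Montgomery, 1994, Chapter 5).

## B Auxiliary Lemmas

**Lemma 8.** *Let $X$ be SLC in $\mathbb R^n$. Define symmetric tensors $T_j$ by the expansion $\log\mathbb Ee^{\langle z,X-\mathbb EX\rangle}=\sum_{j\ge2}\langle T_j,z^{\otimes j}\rangle$ near zero.*

(i) *$\|T_j\|_F\le\sqrt n$ for every $j$.*

(ii) *Suppose that $|u|=1$, that $\langle u,X-\mathbb EX\rangle\le b$ almost surely with $b\ge1$, and that $\mathrm{Var}\langle u,X\rangle\ge s^2>0$. Put $R=64b/s^4$. For every integer $J\ge4(400R)^2$, some $j\in(J,2J]$ has $|\langle T_j,u^{\otimes j}\rangle|\ge(200R)^{-j}$.*

*Proof.* Assume $\mathbb EX=0$.

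(i) Define symmetric tensors $A_j(y)$ by

$$e^{\langle z,y\rangle}/\mathbb Ee^{\langle z,X\rangle}=\sum_{j\ge0}\langle A_j(y),z^{\otimes j}\rangle .$$

Then $A_0=1$ and $\mathbb EA_j(X)=0$ for $j\ge1$. For a symmetric tensor $Q$, we have $\partial_a\langle Q,A_j\rangle=\langle Q(e_a,\cdot),A_{j-1}\rangle$. Induction with the Poincaré inequality gives $\mathbb E\langle Q,A_j(X)\rangle^2\le\|Q\|_F^2$.

Differentiating the expansion in the statement gives $jT_j(e_a,\cdot)=\mathbb E[X_aA_{j-1}(X)]$. By Cauchy–Schwarz, this tensor has Frobenius norm at most $(\mathbb EX_a^2)^{1/2}\le1$. Sum the squares over $a$.

(ii) The function $\Phi(z)=\mathbb Ee^{z\langle u,X\rangle}$ is entire, with $|\Phi(z)|\le e^{|z|^2/2}$. Write $\log\Phi=\sum c_jz^j$ near zero, so that $c_j=\langle T_j,u^{\otimes j}\rangle$.

We first show that $\Phi$ has a zero in $|z|\le R$. Otherwise, (A6) gives $|c_j|\le R^{2-j}$. At $z=4b/s^2\le R/2$, we would have

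$$\log\Phi(z)\ge s^2z^2/2-2z^3/R=\tfrac32bz .$$

This contradicts $\Phi(z)\le e^{bz}$.

Put $R_1=400R$, and list the zeros $z_a$ in $|z|\le R_1$ with multiplicity. Jensen's formula on the circle of radius $eR_1$ shows that there are at most $4R_1^2\le J$ of them. Factor

$$\Phi(z)=\Psi(z)\prod_a(1-z/z_a).$$

On $|z|=2R_1$, each factor in the product has modulus at least 1. Hence $|\Psi|\le e^{2R_1^2}$ throughout that disk. Since $\Psi$ has no zeros in $|z|\le R_1$, (A6) gives

$$\Big|c_j+\frac1j\sum_az_a^{-j}\Big|\le4R_1^{2-j}\le(200R)^{-j}\qquad(j>J).$$

Apply Turán's theorem to the numbers $1/z_a$, rescaled and padded with zeros. For some $j\in(J,2J]$, it gives $|\sum_az_a^{-j}|\ge(44R)^{-j}$. Thus $|c_j|\ge(88R)^{-j}-(200R)^{-j}\ge(200R)^{-j}$. ∎

**Lemma 9.** *Let $d>k$ and $0<\xi\le\min\{\gamma(K),1/2\}$. With $\mathrm{poly}(d,k/\xi)$ examples and time, we can find a $k$-dimensional subspace $V$ with the following property, with probability at least $0.99$. Some intersection $K'$ of at most $k$ halfspaces with normals in $V$ has $\gamma(K\triangle K')\le\xi$.*

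*Proof.* Put $\theta=\xi/(2k)$, $b=\sqrt{2\log(1/\theta)}$ and $\eta=\theta^{C_1}$, for a large absolute constant $C_1$. Let $X$ have law $\gamma$ conditioned on $K$, with covariance $\Sigma$. The matrix $I-\Sigma$ is positive semidefinite and has rank at most $k$.

Estimate $\Sigma$ to operator error $\eta/2$. Let $V$ be spanned by the $k$ lowest eigenvectors of the estimate. Every unit vector $u\perp V$ then has $\mathrm{Var}\langle u,X\rangle\ge1-\eta$.

Write a facet normal as $w_i=ce+c'u$, with unit vectors $e\in V$ and $u\perp V$, and with $c,c'\ge0$. Define

$$H_i'=\{x:c\langle e,x\rangle\le t_i-c'b\}.$$

If $c'=0$, the facet is unchanged, so assume $c'>0$. Then $H_i'\setminus H_i\subseteq\{\langle u,x\rangle>b\}$, which has measure at most $\theta$. It remains to prove $\gamma(K\setminus H_i')\le\theta$, because then $K'=\bigcap_i H_i'$ works.

Suppose otherwise. We have $K\setminus H_i'=K\cap\{\langle e,x\rangle>\tau\}$ for some $\tau\in[-\infty,\infty)$, and $\langle u,x\rangle<b$ on this set.

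Write $X=F(G)$ as in (A5), and split $G=G_\perp+gu$ with $G_\perp\perp u$. The Poincaré inequality gives

$$1-\eta\le\mathbb E|DF\,u|^2\le\mathbb E\langle u,DF\,u\rangle .$$

Since $0\preceq DF\preceq I$, it follows that $\mathbb E|(I-DF)u|^2\le\eta$. Apply the Poincaré inequality twice more, once in $G$ and once in $g$ alone, to obtain

$$\langle u,X\rangle=g+m+E_1,\qquad \langle e,X\rangle=\psi(G_\perp)+E_2,\qquad \mathbb EE_1^2,\ \mathbb EE_2^2\le\eta .$$

Here $\psi(G_\perp)=\mathbb E[\langle e,X\rangle\mid G_\perp]$, and $m=\mathbb E\langle u,X\rangle$ has $|m|\le b$ by (A2).

Put $s=\theta^2/4$. The density of $\langle e,X\rangle$ is at most $1/\theta$, so $\mathbb P(\langle e,X\rangle>\tau+2s)\ge\theta/2$. By Chebyshev's inequality, $\mathbb P(\psi>\tau+s)\ge\theta/4$. By independence, the event

$$\{\psi>\tau+s,\ \ g>2b+1\}$$

has probability at least $\theta^{C_2}$, for an absolute constant $C_2$.

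On this event, if $|E_1|,|E_2|\le s$, then $X\in K\setminus H_i'$ and $\langle u,X\rangle>b$, which is impossible. Hence $\theta^{C_2}\le2\eta/s^2$. This is false once $C_1$ is large enough. ∎

## References

- J. Alman, S. Patel and R. Servedio (2026). Learning functions of halfspaces. arXiv:2603.08700.
- S. Bahmani and J. Romberg (2017). Phase retrieval meets statistical learning theory: a flexible convex relaxation. AISTATS; arXiv:1610.04210.
- A. Blum and R. Kannan (1997). Learning an intersection of a constant number of halfspaces over a uniform distribution. *J. Comput. Syst. Sci.*
- L. Caffarelli (2000). Monotonicity properties of optimal transportation and the FKG and related inequalities. *Comm. Math. Phys.*
- G. De Philippis and A. Figalli (2017). Rigidity and stability of Caffarelli's log-concave perturbation theorem. *Nonlinear Anal.*
- I. Diakonikolas, G. Iakovidis, D. Kane and M. Ma (2026). Gaussian partitioning for reliable learning of multi-index models. arXiv:2611.05264.
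- I. Diakonikolas, D. Kane, V. Kontonis, C. Tzamos and N. Zarifis (2022). Learning general halfspaces with general Massart noise under the Gaussian distribution. STOC; arXiv:2108.08767.
- I. Diakonikolas, L. Ren and N. Zarifis (2024). Reliable learning of halfspaces under Gaussian marginals. arXiv:2411.11238.
- S. Karmalkar, A. Klivans and P. Kothari (2019). List-decodable linear regression. NeurIPS.
- A. Klivans, R. O'Donnell and R. Servedio (2008). Learning geometric concepts via Gaussian surface area. FOCS.
- P. Kothari and J. Steinhardt (2017). Better agnostic clustering via relaxed tensor norms. Preprint.
- M. Ledoux (2001). *The Concentration of Measure Phenomenon.* AMS.
- A. Liu and J. Li (2022). Clustering mixtures with almost optimal separation in polynomial time. STOC.
- L. Lovász and S. Vempala (2007). The geometry of logconcave functions and sampling algorithms. *Random Structures & Algorithms.*
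- M. Michelen and J. Sahasrabudhe (2019). Central limit theorems and the geometry of polynomials. Preprint.
- H. Montgomery (1994). *Ten Lectures on the Interface between Analytic Number Theory and Harmonic Analysis.* AMS.
- S. Patel and S. Vempala (2026). Tight bounds for learning polyhedra with a margin. arXiv:2604.14614.
- A. Prékopa (1973). On logarithmic concave measures and functions. *Acta Sci. Math. (Szeged).*
- P. Raghavendra and M. Yau (2020). List decodable learning via sum of squares. SODA.
- V. Vapnik and A. Chervonenkis (1971). On the uniform convergence of relative frequencies of events to their probabilities. *Theory Probab. Appl.*
- S. Vempala (2010). Learning convex concepts from Gaussian distributions with PCA. FOCS.
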